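\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defin}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\be}{\mathbf e}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title[Mixing $t$-independent and DKP coefficients]{The $L^p$ Dirichlet and regularity problems for elliptic operators that mix transversally independent and Dahlberg--Kenig--Pipher coefficients}
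\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^p$ Dirichlet and regularity problems for real elliptic operators in the upper half space have two separate theories, one for $t$-independent matrices and one for matrices with the Dahlberg--Kenig--Pipher (DKP) condition. We show that every bounded $t$-independent operator homogenizes to a DKP operator, with an error that is a Carleson measure. We then solve both problems for every elliptic matrix obtained by sums, products or smooth functions from $t$-independent matrices, DKP matrices, and functions $\theta(t)$ with $|t\theta'|\le C$. A $t$-independent antisymmetric part in BMO may be added. The bound on $\theta'$ is sharp, already for the operators $\Delta_x+\partial_t((a(x)+b(t))\partial_t)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega=\R^n\times(0,\infty)$, $n\ge2$, with points $X=(x,t)$. This article is about operators $L=-\Div(A\nabla\cdot)$ whose matrix is real, measurable, possibly nonsymmetric, and elliptic:
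\[
\xi^TA(X)\xi\ge\lambda|\xi|^2\qquad\text{for all }\xi\in\R^{n+1}\text{ and a.e. }X\in\Omega .
\]
The symmetric part of $A$ is bounded. The antisymmetric part only has to lie in BMO, as in the work of Seregin, Silvestre, \v Sver\'ak and Zlato\v s on divergence-free drifts \cite{SSSZ}. We write $e\in CM$ if $|e|^2\,dx\,dt/t$ is a Carleson measure.

Ellipticity alone does not give solvability with $L^p$ data \cite{CFK,MM}, and two kinds of additional hypotheses dominate the subject. The first is \emph{$t$-independence}, $A=A(x)$. Here the Dirichlet problem was solved in \cite{JK} for symmetric matrices, in \cite{KKoPT} in the plane, and in \cite{HKMP1} in general. The regularity problem was solved in \cite{HKMP2}. For antisymmetric parts in BMO, the Dirichlet problem is due to \cite{HLMP} and the regularity problem to Pasquariello, Pipher and Ulmer \cite{PPU}.

The second is the \emph{DKP condition}. We call a bounded function $\beta$ a DKP function if $X\mapsto\operatorname{osc}_{B(X,t/2)}\beta$ belongs to $CM$. For DKP matrices the Dirichlet problem was solved in \cite{KP,DPP} and the regularity problem in \cite{DHP,MPT}.

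The two theories have the same conclusions but different proofs. The first uses translation invariance in $t$, while the second differentiates the coefficients in all directions. Perturbation theory \cite{FKP} does not connect them, because a DKP matrix may have no limit as $t\to0$. Ulmer \cite{U1,U2} has allowed rough coefficients to depend on $t$ under an $L^1$ condition on $\partial_tA$, but the DKP condition is an $L^2$ condition. To our knowledge, even the sum of a $t$-independent matrix and a DKP matrix has not been treated. We work with the following class, which contains both.

\begin{defin}[Mixed type]\label{def:mixed}
A real elliptic matrix $A$ is of \emph{mixed type} if
\[
A(x,t)=\bA\big(x,\beta(x,t),\theta(t)\big)+K(x)+E(x,t),
\]
where $(\beta,\theta)$ takes values in $Z=[0,1]^M$ for some $M$, and
\begin{enumerate}
\item[(a)] $\bA(x,z)$ is measurable in $x$ and of class $C^{M+2}$ in $z\in Z$, uniformly in $x$;
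\item[(b)] $\beta$ is a DKP function;
\item[(c)] $\theta$ is locally Lipschitz, and $t\theta'(t)$ is bounded;
\item[(d)] $K\in BMO(\R^n)$ is antisymmetric;
\item[(e)] $X\mapsto\sup_{B(X,t/2)}|E|$ belongs to $CM$.
\end{enumerate}
\end{defin}

Every elliptic matrix in the algebra generated by bounded $t$-independent matrices, DKP matrices and bounded matrices $\theta(t)$ satisfying (c) is of mixed type. If $A_0,A_1$ are bounded and measurable and $B$ is DKP, this includes
\[
A_0(x)+B(x,t),\qquad B(x,t)^TA_0(x)B(x,t),\qquad A_0(x)+\sin(\log t)A_1(x),
\]
whenever these are elliptic. The last example is rough in $x$ and oscillates by a fixed amount on every dyadic range of $t$.

Our first result says that the rough dependence on $x$ can be removed by homogenization. Below, $\cP_t$ is a standard mollifier in $x$ at scale $t$.

\begin{thm}[Homogenization with Carleson error]\label{thm:hom}
Let $A$ be of mixed type. There are $C_0$ and $s>2$ with the following property. For every sufficiently small $\eps>0$ there are a function $e\in CM$, a vector field $\Phi\in W^{1,s}_{loc}(\Omega;\R^{n+1})$, and a real matrix $\bB(X,\vartheta)$, smooth in $X$ and uniformly Lipschitz in $\vartheta$, such that:
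\begin{enumerate}
\item[(i)] $|\Phi|\le C_0\eps t$, and the averages of $|\nabla\Phi|^s$ over the balls $B(X,t/2)$ are bounded;
\item[(ii)] for all $X$, $\vartheta$ and $\xi$,
\[
\xi^T\bB\xi\ge\tfrac\lambda4|\xi|^2,\qquad |\bB|+t|\nabla_X\bB|+t^2|\nabla_X^2\bB|\le C_0,\qquad t|\nabla_X\bB|\le e(X);
\]
\item[(iii)] if $\bar A(X)=\bB(X,\theta(t))+\cP_tK(x)$ and $\bar L=-\Div(\bar A\nabla\cdot)$, then for every $\bar v\in C^{1,1}_{loc}(\Omega)$
\[
L(\bar v+\Phi\cdot\nabla\bar v)=\bar L\bar v+\Div F,\qquad |F|\le e\,\big(|\nabla\bar v|+t|\nabla^2\bar v|\big).
\]
\end{enumerate}
\end{thm}

If $K$ and $\theta$ are absent, then $\bar A$ is a DKP matrix. In this sense \emph{every bounded $t$-independent operator is a DKP operator}. Our main result is the following consequence. The boundary value problems are defined in Section~\ref{sec:def}.

\begin{thm}[Solvability for operators of mixed type]\label{thm:main}
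Let $A$ be of mixed type.
\begin{enumerate}
\item[(i)] The elliptic measures of $L$ and $L^*$ belong to $A_\infty(dx)$. Hence $(D)^L_p$ and $(D)^{L^*}_p$ are solvable for all large $p$.
\item[(ii)] If $1<p<\infty$ and $(D)^{L^*}_{p'}$ is solvable, then $(R)^L_p$ is solvable. In particular, $(R)^L_p$ is solvable for all $p>1$ close to $1$.
\end{enumerate}
\end{thm}

No smallness is assumed. The theorem contains the $A_\infty$ and regularity theorems quoted above for real $t$-independent matrices and for DKP matrices in the half space, including the regularity theorem of \cite{PPU}. When $K=0$ it also applies above a Lipschitz graph, with $t$ the height over the graph, since the flattening shear preserves the class. It does not contain the class of \cite{U1,U2}, where the slices $A(\cdot,t)$ need not lie in a finite-dimensional family. There is no analogue for the Neumann problem, which Mourgoglou \cite{Mo} has shown can fail for every $p$ in each of the two classical classes.

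The theorem requires no summability over scales in the variable $\theta$. The pointwise bound in (c), on the other hand, cannot be weakened by any unbounded factor.

\begin{thm}[Sharpness]\label{thm:sharp}
Let $\Theta:(0,\infty)\to[1,\infty)$ satisfy $\Theta(t)\to\infty$ as $t\to0$. There are a measurable $a:\R\to[1,2]$ and a smooth $b:(0,\infty)\to[1,2]$ with $t|b'(t)|\le\Theta(t)$ such that the elliptic measure of
\[
-\Delta_x-\partial_t\big((a(x_1)+b(t))\partial_t\big)
\]
is not in $A_\infty(dx)$.
\end{thm}

With only one of $a$ and $b$ present, this operator has a solution comparable to $t$, and its elliptic measure is comparable to Lebesgue measure. So sums of good matrices need not be good.

The proof of Theorem~\ref{thm:hom} rests on two observations. First, for a fixed $t$-independent matrix, the errors in homogenization at all scales form a Carleson sequence. This includes the fluxes and the effective matrices, and not only the correctors. Second, these errors depend holomorphically on the matrix. We may therefore choose a different member of a finite-dimensional family on every cube and keep the Carleson estimate. This is where we need complex coefficients.

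Several tools are borrowed. The Carleson estimate is proved with the stopping time and sector decomposition from the solution of the Kato problem \cite{AHLMT}, which \cite{EH} extended to the BMO setting. The corrector in the direction $t$ plays the role of the change of variables in \cite{HKMP1}. Flux correctors and two-scale expansions are classical \cite{JKO}, and they have been applied to elliptic measure for periodic and locally periodic media in \cite{KS,DGMQ}. The duality argument for the regularity problem follows \cite{U2,PPU}, and uses the Poisson--Dirichlet estimates of \cite{MPT,PPU}.

Section~\ref{sec:def} fixes notation and lists the results we quote. Section~\ref{sec:corr} proves the Carleson estimate for correctors. Sections~\ref{sec:hom}, \ref{sec:solv} and~\ref{sec:sharp} prove the three theorems in turn. Two technical lemmas are proved in Appendix~\ref{app}.

\section{Definitions and Notation}\label{sec:def}

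\subsection{Definitions and Notation}
Let $\Gamma(x)=\{(y,t):|y-x|<t\}$ and $W_qg(X)=(\fint_{B(X,t/2)}|g|^q)^{1/q}$. We set
\begin{gather*}
\cN g(x)=\sup_{\Gamma(x)}|g|,\qquad \widetilde\cN_qg=\cN(W_qg),\qquad
\widetilde{\mathcal C}_qg(x)=\sup_{r>0}\frac1{r^n}\int_{B((x,0),r)\cap\Omega}W_qg,\\
\cA g(x)=\Big(\int_{\Gamma(x)}|g|^2\frac{dy\,dt}{t^{n+1}}\Big)^{1/2},\qquad \mathcal Sg=\cA(t\nabla g).
\end{gather*}
The $L^p$ norms of these functions do not depend, up to constants, on the aperture or on the size of the averaging balls. For $1<p<\infty$ and $e\in CM$ we have, by \cite{CMS} and \cite{CV},
\begin{equation}\label{eq:tent}
\int_\Omega|gh|\frac{dX}t\lesssim\|\cA g\|_p\|\cA h\|_{p'},\qquad \|\cA(eg)\|_p\lesssim\|\cN g\|_p .
\end{equation}

Fix an even $\varphi\in C_c^\infty(B(0,1))$ with integral $1$. Let $\cP_t$ and $\mathcal Q_t$ be convolution on $\R^n$ with the $L^1$-normalized dilates of $\varphi(y)$ and $-y\varphi(y)$. Then $\mathcal Q_t1=0$ and $\partial_t\cP_t=\Div_x\mathcal Q_t$. Let $Y_0^{1,2}$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_2$.

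\begin{defin}[$(D)^L_p$ and $(R)^L_p$]
For $f\in C_c^\infty(\R^n)$, let $u$ solve $Lu=0$ with $u-\cP_tf\in Y_0^{1,2}$. The problem $(D)_p^L$ is solvable if $\|\cN u\|_p\le C\|f\|_p$ for all such $f$. The problem $(R)^L_p$ is solvable if $\|\widetilde\cN_2(\nabla u)\|_p\le C\|\nabla f\|_p$ for all such $f$.
\end{defin}

The letter $Q$ denotes a dyadic cube in $\R^n$, with side length $\ell(Q)$. Put $Q^*=11Q$ and $W_Q=2Q\times(\ell(Q)/2,2\ell(Q))$. We write $Q'\sim Q$ if $W_{Q'}$ meets $W_Q$. This includes $Q'=Q$ and implies $2Q'\subset Q^*$. Fix a smooth partition of unity
\[
\chi_Q(x,t)=\chi_Q^0(x)\chi(t/\ell(Q))\in C_c^\infty(W_Q),\qquad \sum_Q\chi_Q=1,
\]
where the $\chi^0_Q\ge0$ are translates and dilates of one function and $\chi\ge0$. We write $g_Q=\fint_Qg$ and $\langle g\rangle_Q=\int\chi_Q^0g/\int\chi_Q^0$.

A sequence $(c_Q)$ is a \emph{Carleson sequence} if $\sum_{Q\subset Q_0}c_Q^2|Q|\le C|Q_0|$ for all dyadic $Q_0$. If functions $e_Q$ are supported in $W_Q$ and their $L^2$ averages form a Carleson sequence, then $\sum_Qe_Q\in CM$. Every $e\in CM$ has bounded $L^2$ averages over the sets $W_Q$.

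\subsection{Weak norms}
Let $s>2$ satisfy $n(\frac12-\frac1s)<\frac12$. It will be fixed in Lemma~\ref{lem:corr}. For a cube $I\subset\R^n$ put $\|g\|_{p,I}=(\fint_I|g|^p)^{1/p}$ and
\[
\|g\|_{-,I}=\sup\Big\{\Big|\fint_Ig\psi\Big|:\ \psi\in C_c^\infty(I),\ \ell(I)\|\nabla\psi\|_{s',I}\le1\Big\}.
\]
The Sobolev embedding and Ne\v cas' inequality give
\begin{equation}\label{eq:necas}
\|g\|_{-,I}\lesssim\|g\|_{s',I},\qquad \|f-f_I\|_{s,I}\lesssim\ell(I)\|\nabla f\|_{-,I}.
\end{equation}
Also $|\langle g\rangle_{Q'}|\lesssim\|g\|_{-,Q^*}$ if $Q'\sim Q$. The following Littlewood--Paley estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:LP}
For every odd $N\ge1$ and every dyadic $Q_0$,
\[
\sum_{Q\subset Q_0}\|g-g_Q\|_{-,NQ}^2\,|Q|\le CN^{C}\int_{NQ_0}|g|^2 .
\]
\end{lemma}

Taking $g=K-K_{Q_0}$, we see that $k_Q:=\sum_{Q'\sim Q}\|K-K_{Q'}\|_{-,(Q')^*}$ is a Carleson sequence. For $Q'\sim Q$ and on $W_Q$ we have
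\begin{equation}\label{eq:kQ}
|K_Q-K_{Q'}|+|\cP_tK-K_Q|+t|\nabla_{x,t}\cP_tK|+|\mathcal Q_tK|\lesssim k_Q\lesssim1 .
\end{equation}

\subsection{Known results for matrices with BMO antisymmetric part}
If $K$ is antisymmetric and $1<p<\infty$, the div-curl lemma \cite{CLMS} gives
\begin{equation}\label{eq:divcurl}
\Big|\int K\nabla u\cdot\nabla v\Big|\lesssim\|K\|_{BMO}\|\nabla u\|_p\|\nabla v\|_{p'}
\end{equation}
on Euclidean space. The integral vanishes if $K$ is constant. By reflection, $\int_\Omega A\nabla v\cdot\nabla w$ extends to a bounded form for $\nabla v\in L^2(\Omega)$ and $w\in Y^{1,2}_0$.

Solutions of real equations in this class satisfy the Caccioppoli inequality and Moser's local bound, and their gradients lie in $L^{2+\delta}_{loc}$ for some $\delta>0$. The Harnack inequality, boundary H\"older continuity, the comparison principle and the doubling of elliptic measure also hold \cite{SSSZ,LP,Li}. We quote two further results. Both apply to every real elliptic $A$ with bounded symmetric part and antisymmetric part in BMO.

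\begin{prop}\label{prop:CME}
Suppose that $t\nabla u\in CM$, with a uniform bound, for all solutions of $Lu=0$ with $|u|\le1$. Then the elliptic measure of $L$ is in $A_\infty(dx)$, and $(D)_p^L$ is solvable for all large $p$.
\end{prop}

This is proved in \cite{KKiPT} from the properties of solutions just listed. See \cite{Li,HLMP} for the BMO setting.

\begin{prop}[\cite{MPT}; {\cite[Theorem 1.1]{PPU}}]\label{prop:PD}
Let $1<p<\infty$ and $1<q<\frac{n+1}n$. Then
\[
\|\widetilde\cN_qg\|_p\lesssim\sup\Big\{\Big|\int_\Omega g\cdot h\Big|:\ h\in L_c^\infty(\Omega),\ \|\widetilde{\mathcal C}_{q'}h\|_{p'}\le1\Big\}.
\]
If $(D)^{L^*}_{p'}$ is solvable, $h\in L^\infty_c(\Omega)$, and $w\in Y_0^{1,2}$ solves $L^*w=-\Div h$, then
\[
\|\cN w\|_{p'}+\|\mathcal Sw\|_{p'}\lesssim\|\widetilde{\mathcal C}_{q'}h\|_{p'} .
\]
\end{prop}

\section{Properties of the correctors}\label{sec:corr}

\subsection{Correctors and effective matrices}
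We may assume that $\xi^T\bA(x,z)\xi\ge\frac\lambda2|\xi|^2$ for all $x$ and $z$. To arrange this, let $0\le\nu\le1$ be a smooth, compactly supported function on the space of matrices. Choose it equal to $1$ on the essential range of $A-K$ and supported in the matrices with ellipticity constant at least $\lambda/2$. Put $\Pi(N)=\nu(N)N+(1-\nu(N))\lambda I$. Then $A-K=\Pi(A-K)=\Pi(\bA)+O(|E|)$, so we can replace $\bA$ by $\Pi(\bA)$.

Let $\mathcal O$ be the open $\lambda/4$-neighborhood of $\{\bA(\cdot,z):z\in Z\}$ among bounded \emph{complex} $(n+1)\times(n+1)$ matrix functions on $\R^n$. For $G\in\mathcal O$ put
\[
a=G+K,\qquad L_a=-\Div(a\nabla\cdot).
\]
In this section all functions depend only on $x$. Thus $\nabla u=(\nabla_xu,0)$, and $\Div$ acts on the first $n$ components. Polynomial growth refers to the $W^{1,2}$ norms on large balls. All estimates are uniform in $G\in\mathcal O$.

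\begin{lemma}\label{lem:corr}
There are $s>2$ with $n(\frac12-\frac1s)<\frac12$, $\kappa>0$ and $C_0$ such that the following holds for all $r>0$.
\begin{enumerate}
\item[(a)] If $h$ has polynomial growth and $r^{-2}h+L_ah=g$, then for every $x\in\R^n$
\[
\int\big(r^{-2}|h|^2+|\nabla h|^2\big)\exp\Big(-\frac{2\kappa|y-x|}r\Big)dy\le C_0r^2\int|g|^2\exp\Big(-\frac{2\kappa|y-x|}r\Big)dy .
\]
\item[(b)] For $\xi\in\mathbb C^{n+1}$ there is a unique $\phi$ of polynomial growth with
\begin{equation}\label{eq:corr}
r^{-2}\phi-\Div\big(a(\xi+\nabla\phi)\big)=0 .
\end{equation}
For every cube $I$, the map $G\mapsto\phi\in W^{1,s}(I)$ is holomorphic. If $\ell(I)\ge r$, then $r^{-1}\|\phi\|_{s,I}+\|\nabla\phi\|_{s,I}\le C_0|\xi|$.
\item[(c)] If $G$ and $\xi$ are real, then $\phi$ is real and $|\phi|\le C_0r|\xi|$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app}. Now fix a small $\eps\in(0,\frac12)$. Implicit constants may depend on $\eps$. The constant $C_0$ may grow from line to line but does not depend on $\eps$.

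Let $\phi_Q^\xi$ solve \eqref{eq:corr} with $r=\eps\ell(Q)$. Define the flux and the effective matrix by
\[
q_Q^\xi=(a-K_Q)(\xi+\nabla\phi_Q^\xi),\qquad B_Q\xi=\langle q_Q^\xi\rangle_Q .
\]
Then $\Div q_Q^\xi=r^{-2}\phi_Q^\xi$. By the H\"older and John--Nirenberg inequalities,
\begin{equation}\label{eq:Bbound}
\|q_Q^\xi\|_{2,Q^*}\le C_0|\xi|,\qquad |B_Q|\le C_0 .
\end{equation}

\begin{lemma}\label{lem:elliptic}
If $G=\bA(\cdot,z)$ and $\eps$ is small, then $\xi^TB_Q\xi\ge\frac\lambda4|\xi|^2$ for real $\xi$.
\end{lemma}

\begin{proof}
Let $|\xi|=1$ and drop the indices. Testing $\Div q=r^{-2}\phi$ with $\chi_Q^0\phi$ gives $\langle q\cdot\nabla\phi\rangle_Q\le C_0\eps$. Integration by parts gives $|\langle\nabla\phi\rangle_Q|\le C_0\eps$. Hence
\[
\xi^TB_Q\xi\ge\langle q\cdot(\xi+\nabla\phi)\rangle_Q-C_0\eps\ge\tfrac\lambda2|\xi+\langle\nabla\phi\rangle_Q|^2-C_0\eps\ge\tfrac\lambda4 .\qedhere
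\]
\end{proof}

\subsection{The Carleson estimate}
We measure the failure of homogenization on $Q$ by the seminorm
\[
\gamma_Q(\xi)=\frac{\|\phi_Q^\xi\|_{s,Q^*}}{\ell(Q)}+\|q_Q^\xi-B_Q\xi\|_{-,Q^*}+\sum_{Q'\sim Q}|(B_Q-B_{Q'})\xi| ,
\]
and we put $\gamma_Q=\max_{|\xi|=1}\gamma_Q(\xi)$.

\begin{prop}\label{prop:carleson}
If $\eps$ is small, then $(\gamma_Q)$ is a Carleson sequence, uniformly in $G\in\mathcal O$.
\end{prop}

\begin{proof}
\textbf{Comparison with one corrector.} Fix $Q_0$ and a unit vector $\xi$. Put $f=\phi_{Q_0}^\xi$, $J=q^\xi_{Q_0}$ and $r_0=\eps\ell(Q_0)$. For $Q\subset Q_0$ define $\zeta_Q=\xi+(\nabla f)_Q$ and
\[
\delta_Q=\|J-J_Q\|_{-,Q^*}+\sum_{N\text{ odd}}\exp\Big(-\frac{\kappa N}4\Big)\Big(\|\nabla f-(\nabla f)_Q\|_{-,NQ}+\frac{\ell(Q)}{\ell(Q_0)^2}\|f\|_{2,NQ}\Big).
\]
Lemma~\ref{lem:LP}, Lemma~\ref{lem:corr}(b) and \eqref{eq:Bbound} control the weak norms. The last term is summable because of the factor $\ell(Q)/\ell(Q_0)$. Thus
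\begin{equation}\label{eq:delta}
\sum_{Q\subset Q_0}\delta_Q^2|Q|\lesssim|Q_0| .
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\gamma_Q(\zeta_Q)\lesssim(1+|K_Q-K_{Q_0}|)\,\delta_Q+k_Q|\zeta_Q| .
\end{equation}

Write $\zeta=\zeta_Q$. Subtract from $f$ an affine function of $x$, so that the difference $\tilde f$ and its gradient have mean zero on $Q$. Then $\zeta+\nabla\tilde f=\xi+\nabla f$, and by \eqref{eq:necas}
\[
\|\tilde f\|_{s,NQ}\lesssim N^{n+1}\ell(Q)\|\nabla f-(\nabla f)_Q\|_{-,NQ}.
\]
Let $Q'\sim Q$, $r=\eps\ell(Q')\le\ell(Q)$ and $h=\tilde f-\phi_{Q'}^\zeta$. Subtracting the two corrector equations gives
\[
r^{-2}h+L_ah=r^{-2}\tilde f-r_0^{-2}f .
\]
Apply Lemma~\ref{lem:corr}(a) at the center of $Q$, and then the Sobolev inequality. This yields
\[
\ell(Q)^{-1}\|h\|_{s,Q^*}+\|\nabla h\|_{2,Q^*}\lesssim\delta_Q .
\]
With $Q'=Q$, it bounds the first term of $\gamma_Q(\zeta)$. Next, $\zeta+\nabla\phi^\zeta_{Q'}=\xi+\nabla f-\nabla h$, and therefore
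\begin{multline*}
q_{Q'}^\zeta-\big[J_Q+(K_{Q_0}-K_{Q'})\zeta\big]\\
=(J-J_Q)+(K_{Q_0}-K_{Q'})\big(\nabla f-(\nabla f)_Q\big)-(a-K_{Q'})\nabla h .
\end{multline*}
The last term is $O(\delta_Q)$ in $\|\cdot\|_{s',Q^*}$. By \eqref{eq:necas} and \eqref{eq:kQ}, the whole right side is $O((1+|K_Q-K_{Q_0}|)\delta_Q)$ in $\|\cdot\|_{-,Q^*}$. The bracket is constant. Applying $\langle\cdot\rangle_{Q'}$, we see that $B_{Q'}\zeta$ equals the bracket up to the same error. With $Q'=Q$ this bounds the second term of $\gamma_Q(\zeta)$. The brackets for $Q$ and $Q'$ differ by $O(k_Q|\zeta|)$, which bounds the third term. This proves \eqref{eq:claim}.

\textbf{Stopping time.} By the divergence theorem and the trace inequality, $|(\nabla f)_{Q_0}|\le C_0\eps^{1/2}\le\frac14$. Let $U$ be the union of the maximal cubes $Q\subset Q_0$ with $\operatorname{Re}\zeta_Q\cdot\bar\xi<\frac12$. Then
\[
\tfrac34|Q_0|\le\operatorname{Re}\int_{Q_0}(\xi+\nabla f)\cdot\bar\xi\le\tfrac12|U|+C_0|Q_0|^{1/2}|Q_0\setminus U|^{1/2},
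\]
so $|Q_0\setminus U|\ge2c_1|Q_0|$ for a constant $c_1>0$. By the weak type bound for the dyadic maximal function, we can choose $C_1$ so that the cubes $Q\subset Q_0$ with $|\zeta_Q|+|K_Q-K_{Q_0}|>C_1$ cover a set of measure at most $c_1|Q_0|$.

Let $\{Q_j\}$ be the maximal cubes of either kind. Then $\sum|Q_j|\le(1-c_1)|Q_0|$. Call $Q\subset Q_0$ \emph{good} if it lies in no $Q_j$. Good cubes satisfy $\operatorname{Re}\zeta_Q\cdot\bar\xi\ge\frac12$ and $|\zeta_Q|\le C_1$. By \eqref{eq:delta} and \eqref{eq:claim},
\begin{equation}\label{eq:good}
\sum_{Q\text{ good}}\gamma_Q(\zeta_Q)^2|Q|\lesssim|Q_0| .
\end{equation}

\textbf{Sectors.} For every dyadic $Q$ choose a unit vector $\xi_Q$ with $\gamma_Q(\xi_Q)=\gamma_Q$. By Hahn--Banach there is a linear functional that is dominated by $\gamma_Q(\cdot)$ and equals $\gamma_Q$ at $\xi_Q$. It attains its Euclidean norm at $\xi_Q$, so
\[
\gamma_Q(\zeta)\ge\gamma_Q\,|\zeta\cdot\bar\xi_Q|\qquad\text{for all }\zeta .
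\]
For a unit vector $\xi$ let $\mathcal D_\xi=\{Q:|\xi_Q-\xi|\le1/(4C_1)\}$. Finitely many of these families cover all dyadic cubes. If $Q\in\mathcal D_\xi$ is good for $(Q_0,\xi)$, then $\gamma_Q\le4\gamma_Q(\zeta_Q)$. So by \eqref{eq:good} the good cubes of $\mathcal D_\xi$ contribute at most $C|Q_0|$ to $\sum\gamma_Q^2|Q|$. Repeating the construction in each $Q_j$, with the same $\xi$, gives
\[
\sum_{Q\in\mathcal D_\xi,\ Q\subset Q_0}\gamma_Q^2|Q|\le C|Q_0|\sum_{m\ge0}(1-c_1)^m\lesssim|Q_0| .\qedhere
\]
\end{proof}

\subsection{Dependence on parameters}
Now take $G=\bA(\cdot,z)$. We write $\phi_Q^i(x,z)$, $q_Q^i(x,z)$ and $B_Q(z)$, where the index $i$ stands for the basis vector $\xi=\be_i$. Let $\Lambda_Q(z)$ be the tuple
\[
\big(\phi_Q^i/\ell(Q),\ \ q_Q^i-B_Q\be_i,\ \ (B_Q-B_{Q'})\be_i\big)_{1\le i\le n+1,\ Q'\sim Q}.
\]
We regard it as an element of a Banach space $Y_Q$, with the norms used in $\gamma_Q(\cdot)$. Thus $\|\Lambda_Q\|\approx\gamma_Q$.

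\begin{cor}\label{cor:param}
The numbers $\gamma_Q^*=\sup_{z\in Z}\big(\|\Lambda_Q(z)\|+\|\nabla_z\Lambda_Q(z)\|\big)$ form a Carleson sequence. Moreover, $|\nabla_zB_Q|\lesssim1$.
\end{cor}

\begin{proof}
Let $\mathcal F$ be a finite family of dyadic subcubes of $Q_0$, and give $\prod_{Q\in\mathcal F}Y_Q$ the norm $(\sum\|y_Q\|^2|Q|)^{1/2}$. The map $G\mapsto(\Lambda_Q)_{Q\in\mathcal F}$ is holomorphic on $\mathcal O$, and Proposition~\ref{prop:carleson} bounds it by $C|Q_0|^{1/2}$. By Cauchy's estimates, its derivatives of order at most $M+1$ obey the same bound at the points $\bA(\cdot,z)$. The map $z\mapsto\bA(\cdot,z)\in L^\infty$ is of class $C^{M+1}$, so the chain rule gives
\[
\sum_{Q\in\mathcal F}\|\partial_z^\alpha\Lambda_Q(z)\|^2|Q|\lesssim|Q_0|\qquad(z\in Z,\ |\alpha|\le M+1).
\]
The fundamental theorem of calculus, used once in each variable, shows that
\[
(\gamma_Q^*)^2\lesssim\sum_{|\alpha|\le M+1}\int_Z\|\partial_z^\alpha\Lambda_Q(z)\|^2dz .
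\]
Multiply by $|Q|$ and sum over $\mathcal F$. The bound for $\nabla_zB_Q$ follows from \eqref{eq:Bbound} and Cauchy's estimates.
\end{proof}

For a matrix field $\sigma$ we write $(\Div\sigma)_j=\sum_k\partial_k\sigma_{jk}$.

\begin{lemma}[Flux correctors]\label{lem:flux}
There are antisymmetric matrices $\sigma_Q^i\in C^1(Z;W^{1,2}(\R^n))$ and vector fields $R_Q^i$ such that
\[
q_Q^i=B_Q\be_i+\Div\sigma_Q^i+R_Q^i\quad\text{on }2Q,
\]
and, for every $z$,
\[
\ell(Q)^{-1}\big(\|\sigma_Q^i\|_{2,2Q}+\|\nabla_z\sigma_Q^i\|_{2,2Q}\big)+\|R_Q^i\|_{2,2Q}\lesssim\gamma_Q^* .
\]
\end{lemma}

\begin{proof}
Rescale so that $\ell(Q)=1$. Let $g=q_Q^i-B_Q\be_i$, and let $\eta\in C_c^\infty(3Q)$ equal $1$ on $2Q$. Put
\[
V=(1-\Delta)^{-1}(\eta g),\qquad\sigma_{jk}=\partial_jV_k-\partial_kV_j,\qquad R=V-\nabla\Div V .
\]
Then $\Div\sigma+R=V-\Delta V=\eta g$, and $\|V\|_{W^{1,2}}\lesssim\|g\|_{-,Q^*}$. Also
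\[
(1-\Delta)\Div V=\eps^{-2}\eta\phi_Q^i+\nabla\eta\cdot g,
\]
so $\|\nabla\Div V\|_2\lesssim\gamma_Q^*$. Finally, $\sigma$ is a fixed linear function of $g\in C^1(Z;L^2(Q^*))$. This gives its regularity in $z$ and the bound for $\nabla_z\sigma$.
\end{proof}

\section{Homogenization with Carleson error (Proof of Theorem~\ref{thm:hom})}\label{sec:hom}

Let $\beta_Q$ be the average of $\beta$ over $W_Q$. Put
\[
z_Q(t)=(\beta_Q,\theta(t)),\qquad a_Q(x,t)=\bA(x,z_Q(t))+K(x).
\]
By (a), (b) and (e) of Definition~\ref{def:mixed},
\[
\alpha_Q=\sup_{W_Q}|A-a_Q|+\sum_{Q'\sim Q}|\beta_Q-\beta_{Q'}|
\]
is a Carleson sequence. We define
\[
\Phi^i(X)=\sum_Q\chi_Q(X)\,\phi_Q^i(x,z_Q(t)),\qquad \bB(X,\vartheta)=\sum_Q\chi_Q(X)B_Q(\beta_Q,\vartheta).
\]

\textbf{Proof of (i) and (ii).} Part (i) follows from Lemma~\ref{lem:corr}(b),(c), together with $\gamma_Q^*\lesssim1$ and $t|\theta'|\lesssim1$. The first two bounds in (ii) follow from Lemma~\ref{lem:elliptic} and \eqref{eq:Bbound}. Corollary~\ref{cor:param} gives the Lipschitz bound in $\vartheta$. Since $\sum\nabla\chi_Q=0$, on $W_Q$ we have
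\[
t|\nabla_X\bB|\lesssim\sum_{Q'\sim Q}|B_Q(\beta_Q,\vartheta)-B_{Q'}(\beta_{Q'},\vartheta)|\lesssim\gamma_Q^*+\alpha_Q .
\]

\textbf{Proof of (iii).} Let $v=\bar v+\Phi\cdot\nabla\bar v$. Fix $Q$ and $i$, and put $\psi=\chi_Q\partial_i\bar v$. Write $\phi,q,B,\sigma,R$ for the objects of Section~\ref{sec:corr} evaluated at $z=z_Q(t)$. They are now functions of $(x,t)$. The gradient $\nabla v$ is the sum over $Q$ and $i$ of the fields
\[
T=\psi\be_i+\nabla(\psi\phi)=\psi\big(\be_i+(\nabla_x\phi,0)\big)+\phi\nabla\psi+\psi\,\partial_t\phi\,\be_{n+1}.
\]
Split $A=(A-a_Q)+K_Q+(a_Q-K_Q)$. We have
\begin{align*}
K_QT&=\psi K_Q\be_i+K_Q\nabla(\psi\phi),\\
(a_Q-K_Q)T&=\psi q+(a_Q-K_Q)\big(\phi\nabla\psi+\psi\,\partial_t\phi\,\be_{n+1}\big).
\end{align*}
The divergence in Lemma~\ref{lem:flux} is taken in $x$ only. In terms of the full divergence, that lemma gives
\[
\psi q=\psi B\be_i+\psi R+\Div(\psi\sigma)-\sigma\nabla\psi-\psi\,\partial_t\sigma\,\be_{n+1}.
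\]
The fields $K_Q\nabla(\psi\phi)$ and $\Div(\psi\sigma)$ are divergence free, by antisymmetry. Up to these two fields, $AT$ equals $\psi(B+\cP_tK)\be_i$ plus
\begin{multline*}
(A-a_Q)T+\psi(K_Q-\cP_tK)\be_i+\psi R\\
+\big((a_Q-K_Q)\phi-\sigma\big)\nabla\psi+\psi\big((a_Q-K_Q)\partial_t\phi-\partial_t\sigma\big)\be_{n+1}.
\end{multline*}

We estimate this error on $W_Q$. There $|\psi|+t|\nabla\psi|\lesssim|\nabla\bar v|+t|\nabla^2\bar v|$, and $|z_Q'|\lesssim1/\ell(Q)$. So for a.e.\ $t$,
\[
\ell(Q)^{-1}\big(\|\phi\|_{s,2Q}+\|\sigma\|_{2,2Q}\big)+\|\partial_t\phi\|_{s,2Q}+\|\partial_t\sigma\|_{2,2Q}+\|R\|_{2,2Q}\lesssim\gamma_Q^* .
\]
Moreover $\|\nabla_x\phi\|_{2,2Q}\lesssim1$, and $\|a_Q-K_Q\|_{m,2Q}\lesssim_m1$ for every $m<\infty$. Since $s>2$, H\"older's inequality shows that the error is at most $e_Q(|\nabla\bar v|+t|\nabla^2\bar v|)$. Here $e_Q$ is independent of $\bar v$, is supported in $W_Q$, and satisfies
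\[
\Big(\fint_{W_Q}e_Q^2\Big)^{1/2}\lesssim\alpha_Q+k_Q+\gamma_Q^* .
\]
The main terms add up to $\bar A\nabla\bar v$. The theorem therefore holds with
\begin{equation}\label{eq:e}
e=C\sum_Q\big(e_Q+(\alpha_Q+k_Q+\gamma_Q^*)\mathbf 1_{W_Q}\big)\in CM .
\end{equation}
\qed

\section{Solvability of the Dirichlet and regularity problems (Proof of Theorem~\ref{thm:main})}\label{sec:solv}

\subsection{Overview of the proof}
Both parts use approximate solutions. For the Dirichlet problem we need one that is comparable to $t$. For the regularity problem we need one with prescribed boundary values. We state the lemma that provides them, deduce the theorem, and then prove the lemma.

For $f\in C_c^\infty(\R^n)$ and $\mu\in\R$, put $u_0=\cP_tf$ and
\[
m=|\mu|+|\nabla u_0|+t|\nabla^2u_0|+t^2|\nabla^3u_0|,\qquad m_0=|\partial_tu_0|+t|\nabla\nabla_xu_0|\lesssim m .
\]
Each term involving $u_0$ is a convolution of $\nabla f$ with a smooth, compactly supported kernel at scale $t$. The kernels in $m_0$ have mean zero. So for $\mu=0$ and $1<p<\infty$,
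\begin{equation}\label{eq:mm}
\|\cN m\|_p+\|\cA m_0\|_p\lesssim\|\nabla f\|_p .
\end{equation}

\begin{lemma}\label{lem:approx}
Let $A$ be of mixed type. There is $e\in CM$ such that, for all real $f$ and $\mu$ as above, there exists $v\in W^{1,s}_{loc}(\Omega)$ with
\[
|v-u_0|\lesssim tm,\qquad \Big(\fint_{W_Q}|\nabla v|^2\Big)^{1/2}\lesssim\sup_{W_Q}m,
\]
and
\[
Lv=\Div F+\frac{F_0}t,\qquad |F|\lesssim em+m_0,\qquad|F_0|\lesssim em_0 .
\]
If $f=0$ and $\mu=1$, then $v\approx t$.
\end{lemma}

\subsection{The Dirichlet problem}
Let $\rho$ be the function $v$ given by the lemma for $f=0$ and $\mu=1$. Then $\rho\approx t$ and $L\rho=\Div F$ with $|F|\lesssim e$.

Let $u$ be a real solution of $L^*u=0$ with $|u|\le1$. Fix $Q_0$ and $0<\delta<\ell(Q_0)$. Choose a smooth $0\le\eta\le1$ that equals $1$ on $Q_0\times(\delta,\ell(Q_0))$, is supported in $2Q_0\times(\delta/2,2\ell(Q_0))$, and satisfies $|\nabla\eta|\lesssim\ell(Q_0)^{-1}+\delta^{-1}\mathbf 1_{t<\delta}$. Then
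\begin{equation}\label{eq:eta}
\sum_Q|W_Q|\sup_{W_Q}|\nabla\eta|\lesssim|Q_0| .
\end{equation}
Put $I=\int\rho\eta\,A\nabla u\cdot\nabla u\approx\int t\eta|\nabla u|^2<\infty$. Testing the equation for $u$ with $u\rho\eta$ gives
\[
-2I=\int A\nabla(\rho\eta)\cdot\nabla u^2=T_1+T_2,
\]
where
\[
T_1=\int A\nabla\rho\cdot\nabla(u^2\eta),\qquad T_2=\int\big(\rho A\nabla\eta\cdot\nabla u^2-u^2A\nabla\rho\cdot\nabla\eta\big).
\]
These integrals converge absolutely, because $\nabla u$ and $\nabla\rho$ are locally integrable to a power larger than $2$. The functions $t\nabla u$, $\nabla\rho$ and $e$ have bounded $L^2$ averages over the sets $W_Q$.

\textbf{Bound for $T_1$.} By the equation for $\rho$, the Cauchy--Schwarz inequality and \eqref{eq:eta},
\[
|T_1|\lesssim\int e|\nabla u|\eta+\int e|\nabla\eta|\lesssim|Q_0|^{1/2}I^{1/2}+|Q_0| .
\]

\textbf{Bound for $T_2$.} The bounded matrix $A-K$ contributes $O(|Q_0|)$, by \eqref{eq:eta}. By antisymmetry, the contribution of $K$ is
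\[
\int K\nabla\eta\cdot\nabla(\rho u^2)=\sum_Q\int(K-K_Q)\nabla\eta\cdot\nabla(\chi_Q\rho u^2).
\]
Both $K-K_Q$ and $\nabla(\chi_Q\rho u^2)$ have bounded $L^2$ averages on $W_Q$. So this is also $O(|Q_0|)$.

Thus $I\lesssim|Q_0|$. Letting $\delta\to0$ shows that $t\nabla u\in CM$, and Proposition~\ref{prop:CME} applies to $L^*$. Since $A^T$ is also of mixed type, it applies to $L$ as well. This proves (i).

\subsection{The regularity problem}
Assume that $(D)^{L^*}_{p'}$ is solvable. Let $u$ be the solution with real data $f\in C_c^\infty(\R^n)$, and let $v$ be given by Lemma~\ref{lem:approx} with $\mu=0$. By \eqref{eq:mm},
\begin{equation}\label{eq:Nv}
\|\widetilde\cN_2(\nabla v)\|_p\lesssim\|\nabla f\|_p .
\end{equation}

We first check the convergence of the integrals below. The function $m$ is supported in $\{|x|\le t+C_f\}$ and is at most $C_f(1+t)^{-n-1}$. Hence $\nabla v$, $(v-u_0)/t$, $F$ and $F_0$ belong to $L^2(\Omega)$. It follows that $u-v\in Y_0^{1,2}$. By Hardy's inequality, the equation for $v$ may be tested with any element of $Y_0^{1,2}$.

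Fix $1<q<\frac{n+1}n$. Let $h\in L^\infty_c(\Omega)$ satisfy $\|\widetilde{\mathcal C}_{q'}h\|_{p'}\le1$, and let $w\in Y^{1,2}_0$ solve $L^*w=-\Div h$. Since $Lu=0$,
\[
\int\nabla(u-v)\cdot h=\int A\nabla(u-v)\cdot\nabla w=\int F\cdot\nabla w-\int\frac{F_0w}t .
\]
By \eqref{eq:tent}, \eqref{eq:mm} and Proposition~\ref{prop:PD}, the right side is at most a constant times
\begin{multline*}
\big(\|\cA(em)\|_p+\|\cA m_0\|_p\big)\|\mathcal Sw\|_{p'}+\|\cA m_0\|_p\|\cA(ew)\|_{p'}\\
\lesssim\|\nabla f\|_p\big(\|\mathcal Sw\|_{p'}+\|\cN w\|_{p'}\big)\lesssim\|\nabla f\|_p .
\end{multline*}
Taking the supremum over $h$ and using \eqref{eq:Nv}, we obtain $\|\widetilde\cN_q(\nabla u)\|_p\lesssim\|\nabla f\|_p$. Finally, the Caccioppoli, Moser and Poincar\'e inequalities bound the $L^2$ average of $\nabla u$ on a ball by its $L^q$ average on a slightly larger ball. So $\|\widetilde\cN_2(\nabla u)\|_p\lesssim\|\widetilde\cN_q(\nabla u)\|_p$, which proves (ii). \qed

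\subsection{Construction of the approximate solutions}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Take $\Phi$ and $\bB$ from Theorem~\ref{thm:hom}, and $e$ from \eqref{eq:e}. We first construct an approximate solution for $\bar L$. The derivative $\theta'$ must not appear in the error, since $t\theta'$ need not belong to $CM$.

For a function $H(X,\vartheta)$ that is smooth in $X$, put
\[
H^\theta(X)=H(X,\theta(t)),\qquad \cI H(X)=\int_0^tH(X,\theta(\tau))\,d\tau .
\]
Derivatives of $H$ itself are taken with $\vartheta$ fixed. Direct differentiation gives
\begin{equation}\label{eq:I}
\nabla\cI H=H^\theta\be_{n+1}+\cI(\nabla_XH),\qquad
\partial_jH^\theta=\partial_t\,\cI(\partial_jH)-\partial_j\,\cI(\partial_tH)\quad(j\le n).
\end{equation}

Write $\bB=\left(\begin{smallmatrix}\bB_\parallel&b\\c&d\end{smallmatrix}\right)$, where $d\ge\lambda/4$ is scalar. Define
\[
g=\nabla_xu_0,\qquad H=\frac{\mu-c\cdot g}d,\qquad \bar v=u_0+\cI H,\qquad v=\bar v+\Phi\cdot\nabla\bar v .
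\]
By Theorem~\ref{thm:hom}(ii), \eqref{eq:I} and $t|\theta'|\lesssim1$,
\[
t|\nabla_XH|\lesssim em+m_0,\qquad t^{-1}|\cI H|+|\nabla\bar v|+t|\nabla^2\bar v|\lesssim m .
\]
With Theorem~\ref{thm:hom}(i), this gives the size estimates for $v$. If $f=0$ and $\mu=1$, then $\bar v\approx t$ and $|\nabla\bar v|\lesssim1$, with constants depending only on $\lambda$ and $C_0$. We fix $\eps$ so small that $|\Phi\cdot\nabla\bar v|\le\bar v/2$ in this case. Then $v\approx t$.

By Theorem~\ref{thm:hom}(iii), it remains to show that $\bar L\bar v$ has the form stated in the lemma.

\textbf{The part $\bB^\theta$.} By \eqref{eq:I}, $\nabla\bar v=(g,H^\theta)+O(em+m_0)$. The choice of $H$ therefore gives
\[
\bB^\theta\nabla\bar v=(U^\theta,\mu)+O(em+m_0),\qquad U=\bB_\parallel g+bH .
\]
Here $\mu$ is constant and $t|\nabla_XU|\lesssim em+m_0$. The second identity in \eqref{eq:I} writes $\Div_xU^\theta$ as the divergence of a field that is $O(em+m_0)$.

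\textbf{The part $\cP_tK$.} We have $\Div((\cP_tK)\nabla\bar v)=V\cdot\nabla\bar v$, where $V_j=\sum_i\partial_i\cP_tK_{ij}$. The field $V$ is divergence free, and $t|V|\lesssim e$ by \eqref{eq:kQ}. We use the identities
\[
\partial_t\cP_tK=\Div_x\mathcal Q_tK,\qquad \partial_i\cP_tK=\partial_t(t\partial_i\cP_tK)-\partial_i(t\partial_t\cP_tK)\quad(i\le n).
\]
With \eqref{eq:kQ}, they show that $V_j=\Div Y_j$ for fields with $|Y_j|\lesssim e$. Hence
\[
V\cdot\nabla\bar v=\Div\Big(V\,\cI H+\sum_{j\le n}g_jY_j\Big)-\sum_{j\le n}Y_j\cdot\nabla g_j+V_{n+1}\partial_tu_0 .
\]
The field under the divergence is $O(em)$. The remaining terms are $O(em_0/t)$.
\end{proof}

\section{Sharpness of the condition on $\theta$ (Proof of Theorem~\ref{thm:sharp})}\label{sec:sharp}

The example is of Riesz product type, like those of \cite{CFK,MM,FKP}. To realize it with a sum $a(x)+b(t)$, we use that the effective coefficient depends on which of $a$ and $b$ oscillates faster.

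\subsection{The Green function at infinity}
We work in the half plane with matrices $\operatorname{diag}(1,d)$, where $2\le d\le4$. By the comparison principle there is a positive solution $\cG$ that vanishes on the boundary, and it is unique up to a constant factor. Its conormal derivative is a doubling measure $\omega_d$, the elliptic measure with pole at infinity. If elliptic measure is in $A_\infty$, then so is $\omega_d$. See \cite{Ke} for the underlying estimates. Adding the variables $x_2,\dots,x_n$ does not change $\cG$. So it is enough to find $d=a(x)+b(t)$ with $\omega_d\notin A_\infty$.

Define
\[
\cH(d)=\sup\Big(\log\frac{\omega_d(I)}{|I|}-\frac1N\sum_{k=1}^N\log\frac{\omega_d(I_k)}{|I_k|}\Big),
\]
where the supremum runs over all intervals $I$ and all partitions of $I$ into equal intervals $I_1,\dots,I_N$. By the reverse Jensen inequality, $\omega_d\in A_\infty$ implies $\cH(d)<\infty$. The quantity $\cH$ is invariant under dilations and horizontal translations.

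It is also lower semicontinuous under $H$-convergence of the matrices on bounded sets \cite{JKO}, and in particular under a.e.\ convergence. Indeed, the functions $\cG$, normalized at $(0,1)$, are bounded in $C^\alpha$ and in $W^{1,2}$ on bounded sets. Every subsequential limit is the function $\cG$ of the limit matrix, and the fluxes converge weakly. Hence the measures $\omega_d$ converge weakly. The limit has no atoms, so they converge on each interval.

\subsection{A family with unbounded $\cH$}
Put $d_0=102/35$ and $d_1=35/12$, and note that $d_0\ne d_1$. Consider real step functions $j(x)$ and $i(t)$, where $j$ is $1$-periodic and $i$ has finitely many steps. Call the pair \emph{admissible} if the two ranges are disjoint and $i>\max j$ near $t=0$. Set
\[
d_{j,i}(x,t)=\begin{cases}d_1&\text{if }j(x)>i(t),\\ d_0&\text{if }j(x)<i(t).\end{cases}
\]

\begin{lemma}\label{lem:unbounded}
The numbers $\cH(d_{j,i})$ are unbounded over admissible pairs.
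\end{lemma}

\begin{proof}
For an admissible pair, $\cG$ is periodic in $x$, by uniqueness and polynomial growth. The coefficient is constant near the boundary. So by reflection and Hopf's lemma, $\omega_d$ has a smooth, positive, periodic density $k$. Normalize it by $\int_0^1k=1$, and put $h(j,i)=-\int_0^1\log k$. Then $h(j,i)\le\cH(d_{j,i})$.

Let $d_*$ be $1$-periodic in $x$, equal to $d_1$ on $(0,\frac12)\times(1,2)$ and to $d_0$ elsewhere in the period strip. It comes from an admissible pair. Its density $k_*$ is not constant. Otherwise, uniqueness for the Cauchy problem would give $\cG=ct$ for $t<1$, and then $\cG=c+c(d_0/d_*)(t-1)$ for $1<t<2$, which is discontinuous. Hence $c_*=-\int_0^1\log k_*>0$.

Let $(j,i)$ be admissible, let $\nu$ be a value of $j$, and put $S=\{j=\nu\}\cap[0,1]$. Choose $\delta>0$ smaller than the distance from $\nu$ to all other values of $i$ and $j$. For large $N$, define a new admissible pair $(j_N,i_N)$ by two changes:
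\begin{enumerate}
\item on $\{j=\nu\}$, put $j_N=\nu+\delta$ where the fractional part of $Nx$ is less than $\frac12$, and $j_N=\nu-\delta$ elsewhere;
\item put $i_N=\nu$ for $1/N<t<2/N$.
\end{enumerate}
The coefficient changes only in the layer $1/N<t<2/N$. So the new densities $k_N$ converge to $k$ weakly as measures.

Divide $[0,1]$ into $N$ equal intervals $I$, and write $k_{N,I}=\fint_Ik_N$. Choose $x_I\in I$. The inequality $\log y\le\log k(x_I)+y/k(x_I)-1$ gives
\[
\limsup_{N\to\infty}\frac1N\sum_I\log k_{N,I}\le\int_0^1\log k .
\]
Suppose that $I\subset S$ has distance at least $N^{-1/2}$ from $\partial S$. After rescaling $I$ to $[0,1]$, the coefficient equals $d_*$ on a boundary box whose size tends to infinity with $N$. So the rescaled functions $\cG$, suitably normalized, converge to that of $d_*$. Near the boundary the coefficient is constant, so the convergence is smooth there. Uniformly over such $I$, we obtain
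\[
\fint_I\log k_N=\log k_{N,I}-c_*+o(1).
\]
On all other intervals, Jensen's inequality gives $\fint_I\log k_N\le\log k_{N,I}$. Hence for large $N$,
\[
h(j_N,i_N)\ge h(j,i)+c_*|S|/2 .
\]

This step leaves the other level sets of $j$ unchanged. Applying it to each value of $j$ in turn increases $h$ by at least $c_*/2$. The whole procedure can be repeated any number of times.
\end{proof}

\subsection{Passage to sums}
Let $w$ be the $1$-periodic function equal to $1$ on $(0,\frac12)$ and to $2$ on $(\frac12,1)$. Given an admissible pair, attach a frequency $N_\nu$ to each value $\nu$ of $i$ or $j$, and put
\[
a(x)=w(N_{j(x)}x),\qquad b(t)=w(N_{i(t)}t).
\]
Send the frequencies to infinity one at a time, in decreasing order of $\nu$. $H$-convergence is local. For matrices $\operatorname{diag}(1,d)$, the formula for laminates \cite{JKO} takes the arithmetic mean of oscillations in $x$ and the harmonic mean of oscillations in $t$.

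Where $j>i$, the limit in $x$ comes first. The result is the harmonic mean of $\frac52$ and $\frac72$, which is $d_1$. Where $j<i$, the limit in $t$ comes first. The result is $\frac12(\frac{12}5+\frac{24}7)=d_0$. So the iterated limit is $d_{j,i}$.

By Lemma~\ref{lem:unbounded} and lower semicontinuity, there are $a_k,b_k$ with values in $[1,2]$ and $\cH(a_k+b_k)>k$. After an a.e.\ approximation we may assume $b_k-1\in C_c^\infty(0,\infty)$. Using lower semicontinuity once more, choose $R_k$ so that $\cH(d)>k$ whenever $d=a_k+b_k$ on $(-R_k,R_k)\times(1/R_k,R_k)$. We also require that $b_k-1$ be supported in $(1/R_k,R_k)$.

Choose $r_k\downarrow0$ so fast that the intervals $J_k=(r_k/R_k,r_kR_k)$ are disjoint and $\Theta\ge\sup_\tau\tau|b_k'(\tau)|$ on $J_k$. Choose $y_k$ so that the intervals $I_k=(y_k-r_kR_k,y_k+r_kR_k)$ are disjoint. Put
\[
a(x)=a_k\big((x-y_k)/r_k\big)\ \text{ on }I_k,\qquad b(t)=b_k(t/r_k)\ \text{ on }J_k,
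\]
and let both functions equal $1$ elsewhere. Then $b$ is smooth, $t|b'|\le\Theta$, and $\cH(a+b)>k$ for every $k$. \qed

\appendix
\section{Technical lemmas}\label{app}

\subsection{The Littlewood--Paley estimate (Proof of Lemma~\ref{lem:LP})}
Since $NQ\subset NQ_0$, we may assume that $g$ is supported in $NQ_0$. Let $\mathbb E_k$ denote averaging over dyadic cubes of side $2^{-k}$, and put $D_k=\mathbb E_k-\mathbb E_{k-1}$. If $\ell(Q)=2^{-k}$, then
\[
g-g_Q=(\mathbb E_kg-g_Q)+\sum_{j\ge1}D_{k+j}g .
\]
The function $D_{k+j}g$ has mean zero on dyadic cubes of side $2^{1-k-j}$, and it is constant on their children. By Poincar\'e's inequality for the test function, and because $n(\frac12-\frac1s)<\frac12$,
\[
\|D_{k+j}g\|_{-,NQ}\lesssim(2^jN)^{-1}\|D_{k+j}g\|_{s,NQ}\le2^{-j/2}\|D_{k+j}g\|_{2,NQ}.
\]
Orthogonality and Minkowski's inequality now bound the contribution of the sum over $j$.

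On $NQ$, the term $\mathbb E_kg-g_Q$ is bounded by the sum of $|g_{Q'}-g_{Q''}|$ over adjacent dyadic cubes of side $2^{-k}$ in $NQ$. So it suffices to prove $\sum|g_{Q'}-g_{Q''}|^2|Q'|\lesssim\|g\|_2^2$, where the sum runs over all adjacent pairs of equal size. Write
\[
g_{Q'}-g_{Q''}=\sum_{j\ge0}\big(D_{k-j}g|_{Q'}-D_{k-j}g|_{Q''}\big).
\]
The $j$th term vanishes unless $Q'$ and $Q''$ have different $j$th ancestors. Such cubes fill a fraction $O(2^{-j})$ of each ancestor. The $j$th term thus has norm $O(2^{-j/2}\|g\|_2)$ in the sum above, and we sum over $j$. \qed

\subsection{Existence and bounds for correctors (Proof of Lemma~\ref{lem:corr})}
By scaling we take $r=1$. By \eqref{eq:divcurl}, the operator $1+L_a:W^{1,p}(\R^n)\to W^{-1,p}(\R^n)$ is bounded for $1<p<\infty$. For $p=2$ it is invertible by the Lax--Milgram lemma, since $\operatorname{Re}(K\nabla u\cdot\nabla\bar u)=0$. Invertibility persists at nearby points of a complex interpolation scale, with bounds depending only on the operator norms; this is \v Sne\u\i berg's theorem, see \cite[Appendix]{ABES}. So $1+L_a$ is uniformly invertible for $p=s$ when $s>2$ is close to $2$.

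Let $\psi$ be smooth with $|\nabla\psi|\le\kappa\le1$. Conjugating $L_a$ by $\exp\psi$ adds to its form the terms
\[
\int\big(u\,G\nabla\psi\cdot\nabla v-v\,G\nabla u\cdot\nabla\psi-uv\,G\nabla\psi\cdot\nabla\psi\big)+\int K\nabla\psi\cdot\nabla(uv).
\]
The last integral equals $\sum_{\ell(Q)=1}\int(K-K_Q)\nabla\psi\cdot\nabla(\chi_Q^0uv)$. By the H\"older, John--Nirenberg and Sobolev inequalities on unit cubes, all the added terms are $O(\kappa\|u\|_{W^{1,p}}\|v\|_{W^{1,p'}})$. So for small $\kappa$ and $p\in\{2,s\}$,
\[
1+L_a:(\exp\psi)W^{1,p}\to(\exp\psi)W^{-1,p}
\]
is an isomorphism, with uniform bounds.

Take $\psi_x(y)=\kappa(1+|y-x|^2)^{1/2}$. The space $(\exp\psi_x)W^{1,2}$ does not depend on $x$, and it contains all functions of polynomial growth. This gives (a) and the uniqueness in (b).

Let $B=B(x,2)$. The distribution $\Div(a\xi)=\Div((a-K_B)\xi)$ has norm $O(|\xi|)$ in $\exp(\psi_x/2)W^{-1,s}$. So \eqref{eq:corr} has a solution of norm $O(|\xi|)$ in $\exp(\psi_x/2)W^{1,s}$. This space lies in $(\exp\psi_x)W^{1,2}$, so the solution is the same for all $x$. This proves the bound in (b). The operator and the right side are affine in $G$, so the solution is holomorphic in $G$.

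For (c), $\phi$ is real by uniqueness. Let $\phi_1\in W_0^{1,2}(B)$ solve $\phi_1+L_a\phi_1=\Div((a-K_B)\xi)$ in $B$. The field $(a-K_B)\xi$ is $O(|\xi|)$ in $L^{2n}(B)$. Also, $K$ drops out of the left side when we test with $(\pm\phi_1-k)_+$. Stampacchia's truncation argument therefore gives $|\phi_1|\lesssim|\xi|$. The function $(\phi-\phi_1)(y)\cos\tau$ solves the real homogeneous equation $(L_a-\partial_\tau^2)u=0$ in $B\times\R$. By Moser's local bound and (b), it is $O(|\xi|)$ on $B(x,1)\times(-1,1)$. \qed

\end{document}
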